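\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\db}{\bar\partial}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\oo}{\mathcal O}
\newcommand{\eb}{\mathcal E}
\newcommand{\cc}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
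\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\ad}{ad}

\title{Tangent cones of Hermitian-Einstein metrics on parabolic sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Hermitian-Einstein metric on a parabolic sheaf has a unique tangent cone at every point, and we compute this cone from the germ of the sheaf. The dimension, the divisor, the real weights and the Hermitian metric of the base are arbitrary, and no energy bound is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Kobayashi-Hitchin correspondence produces a canonical metric from an algebraic object. When the object is singular, so is the metric, and an existence theorem does not say what the metric looks like at the singular points. One expects the answer to be algebraic as well.

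Parabolic structures, which go back to Mehta and Seshadri \cite{MS}, prescribe singularities along a divisor $D$. The correspondence was established for K\"ahler surfaces and smooth divisors in \cite{Bi,LN}, for normal crossings in \cite{SW,Li,Mo}, and for reflexive parabolic sheaves in \cite{JL}. Li and Tian \cite{LT} proved it for non-K\"ahler surfaces with normal crossing divisors, and for smooth divisors in all dimensions. Where $D$ has normal crossings and the flags split simultaneously, the metric can be compared with an explicit diagonal model. No such model is available at a cusp or a tangency of $D$, or at a point where three flags in general position meet.

Without a divisor, the local problem has been solved over K\"ahler manifolds. Tian \cite{Ti} constructed tangent cones by rescaling along subsequences. After special cases in \cite{JSW,CS1}, Chen and Sun \cite{CS3} proved that an admissible Hermitian-Einstein connection on a reflexive sheaf has a unique tangent cone, determined by the stalk of the sheaf. With a divisor, Sibner and Sibner \cite{SS} found the limit holonomy of a finite energy connection along a smooth surface in a four-manifold; see also \cite{KM}. For conical K\"ahler-Einstein metrics with rational angles, uniqueness of tangent cones is the subject of the recent preprint \cite{Ka}. We know of no corresponding theorem for parabolic bundles.

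There are two new difficulties. First, the work of Chen and Sun starts from the monotonicity formula for the energy. In the parabolic non-K\"ahler setting even finiteness of the energy is a delicate matter; see \cite{LT2} for rank two bundles on surfaces with a smooth divisor. Second, different branches of $D$ may collide under rescaling. Their holonomies need not commute, and the weights of the limit are then not determined by any evident rule.

In this paper we solve the local problem for all divisors. A metric is called \emph{adapted} to a parabolic sheaf if it has at most polynomial growth, and has the prescribed growth at general points of $D$ (Definition \ref{def-adapted}). This includes the metrics of \cite{BS,LN,LT}, and every parabolic germ carries an adapted Hermitian-Einstein metric (Remark \ref{rem-local}). To a parabolic germ $\eb$ we attach a semistable homogeneous parabolic sheaf $G$ of degree zero, its \emph{algebraic tangent cone} (Definition \ref{def-atc}). Each Jordan-H\"older factor $S_b$ of $G$ has a scale invariant Hermitian-Einstein metric $K_b$.

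\begin{theorem}\label{thm-main}
Let $\omega$ be a Hermitian metric near $0\in\CC^n$, $n\geq2$. Let $\eb$ be a parabolic germ with real weights along an arbitrary divisor, and let $H$ be a Hermitian-Einstein metric adapted to $\eb$.

There is a hypersurface cone $\cc\subset\CC^n$ such that, as $\lambda\to0$, the pull-backs of $H$ under $z\mapsto\lambda z$ converge to $K=\bigoplus_bK_b$, in suitable holomorphic frames and smoothly on compact subsets of $\CC^n\setminus\cc$.

In particular, the Chern connection of $H$ has a unique tangent cone at $0$, which depends only on $\eb$ and $\omega(0)$.
\end{theorem}

For $n=2$ the limit is flat. So a plane curve singularity with a parabolic structure determines a unitary representation of the fundamental group of a complement of lines, and this is the limit holonomy of every adapted instanton. Example \ref{ex} computes it for three mutually tangent branches.

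The cone $G$ comes from the \emph{optimal extension} $\nu=(\nu_0,\nu_1,\dots)$ of $\eb$ to a resolution (Theorem \ref{thm-optimal}). Its first member is a valuation on the meromorphic sections of $\eb$, and it gives their growth rates.

\begin{theorem}\label{thm-rate}
In the situation of Theorem \ref{thm-main}, every nonzero meromorphic section $v$ satisfies
\[
\lim_{\lambda\to0}\frac{\log|v(\lambda z)|_H}{\log|\lambda|}=\nu_0(v)
\]
for all $z$ outside a hypersurface. The right side does not depend on $\omega$.
\end{theorem}

The optimal extension is a parabolic version of that of Chen and Sun \cite{CS2}, whose construction follows Langton \cite{La}; see \cite{Ha,Lr} for related extensions. We construct it by Perron's method, on the exceptional divisors that record the collisions all at once. The relation between growth rates and algebraic tangent cones comes from \cite{DS,CS1,CS3}, and comparison with model metrics is used in \cite{JSW,CS1}. Our proof of convergence uses no integral curvature estimate. Compactness comes from finite dimensional spaces of homogeneous sections, and the cone property from comparing a metric with its own dilations. For trivial weights this gives a new proof of the uniqueness of the limit connection in \cite{CS3}, valid for non-K\"ahler metrics. We do not study the concentration of energy inside $\cc$, which \cite{CS3} also determines in its setting.

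The paper is arranged as follows.

Section 2 defines parabolic germs, parabolic cones and adapted metrics.

Section 3 constructs the algebraic tangent cone.

Section 4 determines $H$ up to factors $|z|^{o(1)}$ and proves Theorem \ref{thm-rate}.

Section 5 proves Theorem \ref{thm-main}.

Section 6 is an appendix with auxiliary lemmas and the existence of the cone metrics.

\section{Preliminary}

We choose coordinates in which $\omega(0)$ is the Euclidean metric $\omega_0$. Write $\Delta=\ii\Lambda_\omega\partial\db$, and $\Delta_0$, $\Lambda_0$ for the operators of $\omega_0$. Subharmonicity refers to the base metric under consideration. We put $t=-\log|z|$ and $\PP=\PP^{n-1}$. The letters $C$ and $N$ denote constants that may change. A \emph{general point} of a hypersurface is a point outside some nowhere dense analytic subset.

\subsection{Parabolic germs and adapted metrics}

Let $V$ be a finite dimensional vector space over a field with a discrete valuation $\ord$. A \emph{norm} on $V$ is a function $w:V\to\RR\cup\{\infty\}$ such that
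\[
w\Big(\sum g_av_a\Big)=\min_a\big(\ord g_a+w(v_a)\big)
\]
for some basis $v_a$. We say that this basis \emph{splits} $w$ with \emph{weights} $w(v_a)$. Equivalently, $w$ is a valuation on $V$ for which the sets $\{w\geq c\}$ are lattices. Thus a norm is a lattice with a weighted flag in its fibre. Norms pass to subspaces, quotients, duals and tensor products. A norm and a flag of subspaces always have a common splitting basis.

Let $\oo=\oo_{\CC^n,0}$, with fraction field $\KK$. We write $f_P$ for an equation of a prime divisor $P$ of the germ $(\CC^n,0)$.

\begin{definition}
A \emph{parabolic germ} $\eb$ along a reduced divisor $D=\{F=0\}$ is the space $V=\KK^r$ together with a norm $w_P$ for each prime divisor $P$, such that the standard basis splits $w_P$ with weights zero when $P\not\subset D$.
\end{definition}

The elements with $w_P\geq0$ for all $P$ form a reflexive sheaf, and the norms are weighted flags at the generic points of $D$. No compatibility between the flags is required. We are free to enlarge $D$ and then to change the basis. In this way every reflexive parabolic sheaf defines a parabolic germ at each point. We assume $0\in D$.

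For two metrics $H,K$ put $h=K^{-1}H$. Let $\dist(H,K)$ be the operator norm of $\log h$, and $\Tr(H,K)=\tr h+\tr h^{-1}$. Let $I$ be the constant metric.

\begin{definition}\label{def-adapted}
A smooth metric $H$ on the trivial bundle over the complement of $D$ is \emph{adapted} to $\eb$ if
\begin{enumerate}
\item it has \emph{moderate growth}: $\dist(H,I)\leq C(1+|\log|F||)$;
\item near general points of each component $P$ of $D$, it is mutually bounded with $\diag(|f_P|^{2w_P(v_a)})$ in a basis $v_a$ that splits $w_P$.
\end{enumerate}
\end{definition}

The Einstein constant can be removed locally by a smooth conformal factor, which affects neither theorem. So, outside the appendix, \emph{Hermitian-Einstein} means $\Lambda_\omega F_H=0$. We use the following standard facts.

\begin{enumerate}
\item[(F1)] If $v$ is an eigenvector for the largest eigenvalue $\lambda_{\max}$ of $h$ at a point, then in the barrier sense
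\begin{equation}\label{eq-lmax}
\Delta\log\lambda_{\max}\geq\frac{\langle\ii\Lambda_\omega F_Kv,v\rangle_K}{|v|_K^2}-\frac{\langle\ii\Lambda_\omega F_Hv,v\rangle_H}{|v|_H^2}.
\end{equation}
If $H,K$ are Hermitian-Einstein, then $\dist(H,K)$, $\Tr(H,K)$ and $\log|v|_H$ for holomorphic $v$ are subharmonic. If moreover $\Tr(H,K)$ is constant, then $h$ is parallel \cite[Lemma 3.1]{Si}.
\item[(F2)] Bounds on $\dist(H,I)$ and $\Lambda_\omega F_H$ give interior $C^1$ bounds on $H$. For the equations in (F3) they give interior bounds of all orders \cite{BS,ZZZ}.
\item[(F3)] On a compact Hermitian manifold with nonempty boundary and for $\epsilon\geq0$, the equation $\ii\Lambda_\omega F_H+\epsilon\log(H_0^{-1}H)=0$ has a solution equal to $H_0$ on the boundary \cite{Do,Zh}, \cite[Section 5]{ZZZ}.
\item[(F4)] For $R<1$, a nonnegative subharmonic function on the unit ball $B_1$ is bounded on $B_R$ by $C(R)$ times its integral over $\{1/2<|z|<1\}$, or over the unit sphere \cite[Theorem 9.20]{GT}. If $u$ is bounded and subharmonic near $0$, then $u(\lambda z)$ tends to a constant in $L^1_{loc}$ as $\lambda\to0$. If $u$ is bounded and subharmonic on $\CC^n$, then $u(\lambda z)\to\sup u$ in $L^1_{loc}$ as $\lambda\to\infty$.
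\end{enumerate}

Let $H$ be adapted and Hermitian-Einstein. By (F1) and Lemma \ref{lem-remove}, for $v\neq0$ in $V$ or in a tensor power of $V$,
\begin{equation}\label{eq-sub}
\log|v|_H-\sum_Pw_P(v)\log|f_P|\quad\text{extends subharmonically across }D.
\end{equation}
In rank one this function is harmonic. In the same way, if $H$ and $K$ are both adapted and Hermitian-Einstein, then $\dist(H,K)$ and $\Tr(H,K)$ extend as locally bounded subharmonic functions.

\subsection{Parabolic cones}

The homogeneous rational functions on $\CC^n$ form a graded field.

\begin{definition}
A \emph{parabolic cone} $G$ is an $\RR$-graded vector space of finite rank over this graded field, together with a norm $\bar w_Q$ for each irreducible hypersurface $Q\subset\PP$. Each $\bar w_Q$ is split by a homogeneous basis, and one basis splits almost all of them with weights zero. If $\sigma$ is a generator of $\det G$, homogeneous of degree $d(\sigma)$, then
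\[
\deg G=\sum_Q\bar w_Q(\sigma)\deg Q-d(\sigma).
\]
Stability and semistability are tested on graded subspaces with the induced norms.
\end{definition}

The part of $G$ of a given degree is a reflexive parabolic sheaf on $\PP$. Hence Harder-Narasimhan and Jordan-H\"older filtrations exist. The degrees that occur in a stable cone lie in one class modulo $\ZZ$.

A homogeneous basis $\bar e_a$ of degrees $\alpha_a$ identifies $G$ with a trivial bundle off a hypersurface cone. For a metric $K$ with matrix $K_{aa'}$ and for $\tau\in\CC$, put
\[
(\delta_\tau^*K)_{aa'}(z)=e^{-\alpha_a\tau-\alpha_{a'}\bar\tau}K_{aa'}(e^\tau z).
\]
We call $K$ \emph{homogeneous} if $\delta_\tau^*K=K$ for all $\tau$. Let $\xi=\sum z_k\partial/\partial z_k$, and let $L$ be the operator $L(g\bar e_a)=(\xi g+\alpha_ag)\bar e_a$. The endomorphism
\[
\Psi(K):=\nabla^K_\xi-L=\frac{\partial}{\partial\tau}\Big|_{\tau=0}K^{-1}\delta_\tau^*K
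\]
vanishes exactly when $K$ is homogeneous. A parallel endomorphism $B$ satisfies
\begin{equation}\label{eq-LB}
LB=-[\Psi(K),B].
\end{equation}
In particular, parallel endomorphisms of a homogeneous metric are homogeneous of degree zero.

\begin{proposition}\label{prop-cone}
Let $S$ be a stable parabolic cone of degree zero. Let $\cc$ be a hypersurface cone which contains a hyperplane, and outside which a given basis splits all norms with weights zero. Then $S$ has a homogeneous adapted metric $K$ on $\CC^n\setminus\cc$ with $\Lambda_0F_K=0$. It is unique up to a constant factor.
\end{proposition}

\begin{proof}
If $\alpha$ is a degree that occurs in $S$, then the part of degree $\alpha$ is a stable parabolic sheaf of slope $\alpha$ on $\PP$. Proposition \ref{prop-exist} gives it an adapted metric $k$ that is Hermitian-Einstein for the Fubini-Study metric. Take $K=|z|^{2\alpha}k$.

If $K'$ is another solution, then $\Tr(K,K')$ is subharmonic on $\CC^n$ and scale invariant, hence constant. So $K^{-1}K'$ is parallel. Its eigenbundles decompose $S$, so it is a scalar.
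\end{proof}

\section{Algebraic tangent cone}

By Hironaka's theorem there is a projective morphism $Y\to\operatorname{Spec}\oo$, an isomorphism off $D$, such that $Y$ is regular, dominates the blow-up $\Bl$ of the origin, and the preimage $\widetilde D$ of $D$ has simple normal crossings. We fix one. Let $E_0$ be the strict transform of the exceptional divisor $\PP\subset\Bl$. Let $E_1,\dots,E_s$ be the components of $\widetilde D$ whose images in $\Bl$ are hypersurfaces of $\PP$.

For an irreducible hypersurface $Q\subset\PP$, let $Y_Q$ be the base change of $Y$ to the local ring of $\Bl$ at the generic point of $Q$. This is a regular surface, obtained by blowing up points. Its exceptional curves are the generic fibres $\Gamma_i$ of those $E_i$ that lie over $Q$.

For $i\geq1$, a \emph{point} of $E_i$ will mean a closed point of $\Gamma_i$, and $\deg_i$ is the degree on $\Gamma_i$ over $\CC(Q)$. The \emph{points} of $E_0$ are the closed points of the curves $E_0\cap Y_Q$, one for each $Q$, and $\deg_0$ is the degree of the push-forward to $\PP$. At a point $q$ of $E_i$, let $P_q$ be the other component of $\widetilde D$ through $q$. If there is none, let $P_q$ be any curve transverse to $E_i$.

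\begin{definition}
An \emph{extension} of $\eb$ is a collection $\nu=(\nu_0,\dots,\nu_s)$, where $\nu_i$ is a norm on $V$ with respect to $\ord_{E_i}$. We also write $w_{E_i}=\nu_i$.
\end{definition}

Now every curve of every $Y_Q$ carries a norm. By Lemma \ref{lem-basis}, at each point $q$ of $E_i$ there is a basis $v_a$ of $V$ that splits the norms of all curves through $q$, with weights zero except along $E_i$ and $P_q$. We call it a \emph{basis at $q$}.

Put $\gr_i\nu=\bigoplus_c\{\nu_i\geq c\}/\{\nu_i>c\}$, a graded vector space over $\gr_i\KK$. For a nonzero homogeneous element $\bar v$, let $w_q(\bar v)$ be the maximum of $w_{P_q}(v)$ over all representatives $v$ that have nonnegative norm along the curves through $q$ other than $E_i$ and $P_q$. In a basis at $q$,
\[
w_q\Big(\sum\bar g_a\bar v_a\Big)=\min_a\big(\ord_q\bar g_a+w_{P_q}(v_a)\big),
\]
where $\bar g_a$ is viewed as a rational section of a power of the conormal bundle. So $\gr_i\nu$ is a finite direct sum of parabolic sheaves, one for each class of degrees modulo $\ZZ$. A line generated by an element $\bar v$ of degree $c$ has the \emph{degree}
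\[
c\deg_i(E_i|_{E_i})+\sum_qw_q(\bar v)\deg_iq .
\]
This is independent of $\bar v$, because principal divisors have degree zero. Taking determinants defines the degree of any graded subquotient, and hence the slopes $\mu_{\min}$ and $\mu_{\max}$. A \emph{morphism} is a graded linear map that does not decrease any $w_q$. A nonzero morphism $G\to G'$ forces $\mu_{\min}(G)\leq\mu_{\max}(G')$, and a surjective one forces $\mu_{\min}(G)\leq\mu_{\min}(G')$.

We need four operations on extensions.

\smallskip
(a) \emph{Inclusion.} If $\nu\leq\nu'$, the identity of $V$ induces morphisms $\gr_i\nu\to\gr_i\nu'$. This is clear from the definition of $w_q$.

\smallskip
(b) \emph{Twisting.} Exceptional curves have a negative definite intersection matrix. So there is a divisor $\Theta'=\sum_{i\geq1}\theta'_iE_i$ with $\theta_i'>0$ and $\deg_i\Theta'<0$ for $i\geq1$. The divisor of the maximal ideal has $\deg_0=-1$ and $\deg_i=0$ for $i\geq1$. Adding a large multiple of it to $\Theta'$, we get $\Theta=\sum_{i\geq0}\theta_iE_i$ with $\theta_i>0$ and $\deg_i\Theta<0$ for all $i$. The extension $\nu+c\Theta:=(\nu_i+c\theta_i)$ has all slopes on $E_i$ changed by $c\deg_i\Theta$.

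\smallskip
(c) \emph{Perturbation.} Suppose $|\nu'_i-\nu_i|\leq\eps$ for all $i$, where $\eps$ is less than half of every gap between values of the $\nu_i$. Then each $\nu_i$ is a monotone function of $\nu_i'$ that commutes with integer translations. So a basis at $q$ for $\nu'$ is one for $\nu$. It follows that $\nu_i'-\nu_i$ defines a filtration of $\gr_i\nu$ whose graded space is $\gr_i\nu'$, up to changes of size at most $\eps$ in the degrees and in the $w_q$. The $w_q$ change only at the finitely many points $E_i\cap E_k$. Therefore
\begin{equation}\label{eq-perturb}
\mu_{\min}(\gr_i\nu)\geq\mu_{\min}(\gr_i\nu')-C\eps ,
\end{equation}
with $C$ depending only on $Y$.

\smallskip
(d) \emph{Raising.} Let $G_1\subset\dots\subset G_\ell=\gr_i\nu$ be a flag of graded subspaces, and let $\eps_1>\dots>\eps_\ell\geq0$ be small. Define $\nu'_i(v)=\nu_i(v)+\eps_b$, where $b$ is minimal with $\bar v\in G_b$, and leave the other $\nu_k$ unchanged. By (c), $\gr_i\nu'=\bigoplus_bG_b/G_{b-1}$, with the induced $w_q$ and with the degrees of homogeneous elements raised by $\eps_b$. By (a), $\mu_{\min}(\gr_k\nu')\geq\mu_{\min}(\gr_k\nu)$ for $k\neq i$.

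\begin{theorem}\label{thm-optimal}
There is a unique extension $\nu$ such that every $\gr_i\nu$ is semistable of degree zero. We call it the \emph{optimal extension}.
\end{theorem}

\begin{proof}
Call $\nu$ a subsolution if $\mu_{\min}(\gr_i\nu)\geq0$ for all $i$, and a supersolution if $\mu_{\max}(\gr_i\nu)\leq0$ for all $i$. Both exist by (b).

We first show that a subsolution $\nu$ lies below a supersolution $\nu'$. Let $c$ be minimal with $\nu\leq\nu'+c\Theta$. Since $\nu_i-\nu'_i$ takes finitely many values, equality is attained for some $i$ and some nonzero vector. This gives a nonzero morphism $\gr_i\nu\to\gr_i(\nu'+c\Theta)$. If $c>0$, the target has $\mu_{\max}<0$, which is impossible. This proves the claim, and with it uniqueness.

For subsolutions $\nu,\nu'$, the lattices $\{\nu_i\geq c\}+\{\nu'_i\geq c\}$ define an extension $\nu''\geq\nu,\nu'$. The morphism $\gr_i\nu\oplus\gr_i\nu'\to\gr_i\nu''$ is surjective, so $\nu''$ is a subsolution. Thus the subsolutions form a directed set that is bounded above, and their pointwise supremum $\nu^*$ is an extension. By testing on bases that split the $\nu_i^*$, we find for each $\eps>0$ a subsolution between $\nu^*-\eps$ and $\nu^*$. By \eqref{eq-perturb}, $\nu^*$ is a subsolution.

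Suppose $\mu_{\max}(\gr_i\nu^*)>0$ for some $i$. Use (d) to raise $\nu_i^*$ slightly on the maximal destabilizing subspace. This subspace keeps a positive slope, and the quotient still has $\mu_{\min}\geq0$. So we obtain a larger subsolution, a contradiction.
\end{proof}

By uniqueness, the optimal extension commutes with duals and determinants.

The graded field $\gr_0\KK$ consists of the homogeneous rational functions on $\CC^n$. Let $q$ be the point of $E_0$ over $Q$, and let $m_Q$ be the order of the maximal ideal along $P_q$. For any extension $\nu$ we define, on $\gr_0\nu$,
\begin{equation}\label{eq-wbar}
\bar w_Q(\bar v)=w_q(\bar v)-m_Q\,d(\bar v).
\end{equation}
On functions this is the usual order along $Q$, as one checks for a linear form and for functions of degree zero. So $\gr_0\nu$ is a parabolic cone. Since $\deg_0(E_0|_{E_0})=-1-\sum m_Q\deg Q$, the two definitions of degree agree.

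\begin{definition}\label{def-atc}
The \emph{algebraic tangent cone} of $\eb$ is the parabolic cone $G=\gr_0\nu$, where $\nu$ is the optimal extension.
\end{definition}

\begin{example}\label{ex}
Let $n=r=2$, and let $D$ have the branches $P_k=\{z_2=kz_1^2\}$, $k=1,2,3$. Take pairwise independent vectors $l_1,l_2,l_3\in\CC^2$. Let $w_{P_k}$ have weight $\gamma_k$ on $l_k$ and $-\gamma_k$ on the other two, where $\gamma_1\geq\gamma_2\geq\gamma_3>0$ and $\sum\gamma_k\leq1$. Put
\[
\beta=\max(0,\gamma_1-\gamma_2-\gamma_3).
\]
Two blow-ups give curves with $E_0^2=-2$ and $E_1^2=-1$, and all $P_k$ meet $E_1$. Let the basis $(l_1,l_2)$ split $\nu_0$ with weights $(\beta,-\beta)$ and $\nu_1$ with weights $(2\beta,-2\beta)$.

If $\beta>0$, the line $l_1$ and the quotient by it have degree zero on both curves. If $\beta=0$, then $\gr_0\nu$ is trivial, and $\gr_1\nu$ is a trivial bundle with three flags. Its lines have degree at most $\max(\gamma_1-\gamma_2-\gamma_3,\sum\gamma_k-1)\leq0$. In both cases $\nu$ is optimal, and the tangent cone is $\diag(|z_2|^{2\beta},|z_2|^{-2\beta})$. When the weights satisfy the triangle inequality, the three holonomies cancel completely in the limit.
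\end{example}

\section{Growth of the metric}

Let $H$ be as in Theorem \ref{thm-main}, and let $\nu^*$ be the optimal extension. Fix a Jordan-H\"older filtration $G_1\subset\dots\subset G_\ell=G$, with factors $S_b$ of rank $r_b$. Choose a homogeneous basis $\bar e_a$ of $G$ that is compatible with the filtration, of degrees $\alpha_a$. Lift it to a basis $e_a$ of $V$, which then splits $\nu^*_0$. We enlarge $D$ so that $e_a$ is a frame off $D$, keeping $Y$ fixed. All matrices refer to this frame. We regard a homogeneous element $\sum g_a\bar e_a$ of $G$, or of $S=\bigoplus S_b$, as the element $\sum g_ae_a$ of $V$.

Let $\cc=\{f=0\}$ be a reduced cone that contains a hyperplane, the tangent cone of $D$, the images of $E_1,\dots,E_s$, and every $Q$ for which $\bar e_a$ does not split $\bar w_Q$ with weights zero. Write $\cc_j=\{f_j=0\}$ for its components, with $f=\prod f_j$, $d_j=\deg f_j$ and $\max_{|z|=1}|f_j|=1$. We abbreviate $\bar w_{\cc_j}$ and $m_{\cc_j}$ to $\bar w_j$ and $m_j$. Let $K=\bigoplus K_b$ be given by Proposition \ref{prop-cone}. Put
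\[
\rho_j=|f_j|/|z|^{d_j},\qquad\rho=\prod\rho_j,\qquad\Omega_\delta=\{z\neq0\text{ near }0:\ \rho\geq|z|^\delta\}.
\]
The number $\delta>0$ is small, and will be decreased finitely many times. Then $\Omega_\delta$ misses $D$.

We say that an estimate holds \emph{near general points} of $\cc_j$ if it holds on $\Omega_\delta\cap U$, for some conical neighbourhood $U$ of each point of $\cc_j\subset\PP$ outside a nowhere dense algebraic subset. For example, a function $g\in\KK$ with initial form $\bar g$ satisfies $g=\bar g\,(1+O(|z|\rho^{-N}))$ there. So for $\delta$ small in terms of $g$,
\begin{equation}\label{eq-g}
|g|\asymp|z|^{\ord_0g}\rho^{\ord_{\cc_j}\bar g}\quad\text{near general points of }\cc_j .
\end{equation}

\begin{theorem}\label{thm-growth}
\leavevmode
\begin{enumerate}
\item For each nonzero $v\in V$ there is $\delta>0$ such that, for every $\eta>0$,
\[
\log|v|_H\leq\nu^*_0(v)\log|z|+\bar w_j(\bar v)\log\rho+\eta t\quad\text{near general points of }\cc_j .
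\]
The excluded subset of $\cc_j$ may depend on $\eta$.
\item On $\Omega_\delta$ we have $\dist\big(H,\diag(|z|^{2\alpha_a})\big)\leq o(t)+N|\log\rho|$.
\item The ratio $\det H/\det K$ tends to a positive constant as $z\to0$ in $\Omega_\delta$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm-rate} follows from (2) by expanding $v$ in the basis $e_a$.

For any extension $\nu$, let $c(\nu)$ be the infimum of the numbers $c$ with the following property: every $v\in V$ satisfies $|v|_H=O(|z|^{\nu_0(v)-c})$, locally uniformly in the directions outside some hypersurface. It suffices to test a basis that splits $\nu_0$. Moderate growth gives $c(\nu)<\infty$.

\begin{lemma}\label{lem-mean}
Let $u$ be subharmonic near $0$. If $u\leq at+O(1)$ locally uniformly in the directions outside a hypersurface, then $u\leq at+o(t)$ uniformly.
\end{lemma}

\begin{proof}
The function $(u(e^{-T}z)-aT)^+$ is $O(T)$ on $\{1/4<|z|<2\}$, and it is $O(1)$ outside a subset of arbitrarily small measure. Apply the local maximum principle.
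\end{proof}

The next lemma is the only place where the analysis meets the divisors $E_1,\dots,E_s$.

\begin{lemma}\label{lem-neck}
Suppose that $\mu_{\min}(\gr_i\nu)\geq0$ for all $i\geq1$, and that $c(\nu)\leq c$. For each nonzero $v\in V$ there is $\delta>0$ such that, for every $\eta>0$,
\[
\log|v|_H\leq\nu_0(v)\log|z|+\bar w_j(\bar v)\log\rho+(c+\eta)t\quad\text{near general points of }\cc_j .
\]
Here $\bar w_j$ is defined by \eqref{eq-wbar} for $\nu$.
\end{lemma}

\begin{proof}
Let $Q=\cc_j$, let $q\in E_0$ be the point over $Q$, and let $x,y$ be equations of $E_0,P_q$ at $q$. The ring $\oo_{Y,q}$ arises from the local ring of $\Bl$ by blowing up the point on $E_0$ successively $m_j$ times. So if $\delta<1/(m_j+1)$, then near general points of $Q$ each element of $\oo_{Y,q}$ is bounded, and
\[
|x|\asymp|z|\rho^{-m_j},\qquad|y|\asymp\rho .
\]
For a member $v$ of a basis at $q$, the assertion therefore reads
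\begin{equation}\label{eq-neck}
\log|v|_H\leq\nu_0(v)\log|x|+w_{P_q}(v)\log|y|+(c+\eta)t .
\end{equation}
The general case follows by expanding in such a basis and using \eqref{eq-g}. Indeed, terms with larger $\nu_0$ carry an extra positive power of $|z|$, so they are negligible when $\delta$ is small.

Let $\eps>0$ and $\nu'=\nu-\eps\Theta'$. Then $\nu_0'=\nu_0$, and $\mu_{\min}(\gr_i\nu')>0$ for $i\geq1$. Let $\mathcal T$ be the sheaf on $Y_Q$ of elements of $V^{\otimes k}$ whose norm, for $\nu'$, is nonnegative along every curve. It is locally free by Lemma \ref{lem-basis}. Its restriction to $\Gamma_i$ is an iterated extension of the vector bundles that underlie the parts of $(\gr_i\nu')^{\otimes k}$ of degree in $[0,1)$.

On a curve in characteristic zero, tensor products of semistable parabolic bundles are semistable (by the correspondence of \cite{MS}, or by Proposition \ref{prop-exist}, and the Lefschetz principle). So these vector bundles have $\mu_{\min}\geq k\mu_{\min}(\gr_i\nu')-C$, with $C$ independent of $k$. For large $k$ they are ample \cite{Hs}. Then $\mathcal T$ is ample on the closed fibre of $Y_Q$, hence relatively ample \cite[4.7.1]{EGA}. Consequently some $\operatorname{Sym}^l\mathcal T$ is generated by finitely many global sections.

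Such a section is an element $\sigma\in V^{\otimes kl}$ with $\nu_0(\sigma)\geq0$, and with $w_P(\sigma)\geq0$ whenever $f_j$ divides the initial form of $f_P$. So there is $g\in\oo$, with initial form prime to $f_j$, such that $w_P(g\sigma)\geq0$ for all $P$. By \eqref{eq-sub}, $\log|g\sigma|_H$ is subharmonic. Lemma \ref{lem-mean} then gives
\[
\log|\sigma|_H\leq(klc+o(1))\,t\quad\text{near general points of }Q .
\]

Now take the least integers $p,p'$ for which $x^py^{p'}v^{\otimes k}$ lies in $\mathcal T_q$. Thus $p=-k\nu_0(v)+O(1)$ and $p'=-kw_{P_q}(v)+O(1+k\eps)$. The $l$-th power of this element is a combination of the sections $\sigma$ with coefficients in $\oo_{Y,q}$. Since $\log|x|$ and $\log|y|$ are $O(t)$ on $\Omega_\delta$, we obtain \eqref{eq-neck} with $\eta=C(\eps+1/k)$.
\end{proof}

\begin{proposition}\label{prop-excess}
We have $c(\nu^*)\leq0$.
\end{proposition}

\begin{proof}
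Raise $\nu_0^*$ along the flag $G_b$ by small numbers $\eps=\eps_1>\dots>\eps_\ell\geq0$, as in (d), and call the result $\nu$. It satisfies the slope hypothesis of Lemma \ref{lem-neck}. Put $C_0=1+\sum m_jd_j$. Since $c(\nu^*)\leq c(\nu)$, it suffices to prove that $c:=c(\nu)\leq C_0\eps$. Suppose not.

By \eqref{eq-wbar}, $\gr_0\nu$ is $\bigoplus S_b$ with the degrees of $S_b$ raised by $\eps_b$ and its norms $\bar w_j$ lowered by $m_j\eps_b$. The corresponding model is
\[
K^\eps=\bigoplus_b\Big(|z|\prod_j\rho_j^{-m_j}\Big)^{2\eps_b}K_b .
\]
Let $u=\frac12\log\lambda_{\max}((K^\eps)^{-1}H)$. Apply Lemma \ref{lem-neck} to homogeneous bases of the $S_b$ that split the $\bar w_j$, and fix $\delta$ accordingly. Since $K_b$ is adapted, for every $\eta>0$ we get $u\leq(c+\eta)t$ near general points of $\cc$. By moderate growth, $u\leq M_0t$ on all of $\Omega_\delta$ for some $M_0$.

Lemma \ref{lem-curv} gives $|F_{K^\eps}|\leq C|z|^{-2}\rho^{-N}$. Also $\omega-\omega_0=O(|z|)$, and on the block $S_b$ we have $\ii\Lambda_0F_{K^\eps}=2\eps_bC_0\Delta_0t$. By \eqref{eq-lmax}, if $\delta$ is small,
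\[
\Delta u\geq C_0\eps\,\Delta_0t-C|z|^{-3/2}\quad\text{on }\Omega_\delta .
\]
Here $\Delta_0t$ is a negative multiple of $|z|^{-2}$.

Choose $\theta>0$ so small that $c':=c-\theta\deg f-\theta\delta/2>C_0\eps$. Let $\Sigma\subset\cc$ be the set excluded for $\eta=\theta\delta/4$. Take the function $\psi=\mu t+\psi_0$ of Lemma \ref{lem-barrier} for $\Sigma$ and $M=M_0/\delta$, with $\mu\leq\theta\delta/4$. For $\kappa>0$ put
\[
\Phi=c't-\theta\log|f|+\psi+\kappa|z|^{-1}.
\]
Then $u-\Phi$ is subharmonic on $\Omega_\delta$, in a ball that does not depend on $\kappa$, and it tends to $-\infty$ at the origin.

On the boundary $\{\rho=|z|^\delta\}$ we have $c't-\theta\log|f|=(c+\theta\delta/2)t$. This dominates $u$ outside the neighbourhood $U_\Sigma$ of Lemma \ref{lem-barrier}. Over $U_\Sigma$ we have $\psi\geq M_0t-C$. The maximum principle gives $u\leq\Phi+C$, with $C$ independent of $\kappa$.

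Let $\kappa\to0$. Locally uniformly in the directions outside $\cc$, we get $u\leq(c-\theta\delta/4)t+O(1)$. In these directions $|e_a|_{K^\eps}\asymp|z|^{\nu_0(e_a)}$. So $c(\nu)\leq c-\theta\delta/4$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-growth}]
Part (1) follows from Lemma \ref{lem-neck} and Proposition \ref{prop-excess}.

For large $N$, the function $\log|F^Ne_a|_H$ is subharmonic by \eqref{eq-sub}. By Proposition \ref{prop-excess} and Lemma \ref{lem-mean}, it is at most $(N\ord_0F+\alpha_a)\log|z|+o(t)$. On $\Omega_\delta$ we have $|F|\geq C^{-1}|z|^{\ord_0F}\rho^{N'}$. This is the upper bound in (2). The lower bound is the upper bound for the dual germ.

Put $q_j=\bar w_j(\bar e_1\wedge\dots\wedge\bar e_r)$. By \eqref{eq-sub} in rank one, $\det K$ is a constant multiple of $\prod|f_j|^{2q_j}$. Likewise $\det H$ is a smooth positive function times $\prod_P|f_P|^{2w_P(e_1\wedge\dots\wedge e_r)}$. So on $\Omega_\delta$ it is asymptotic to a constant multiple of $\prod|f_j|^{2q_j'}$, for some real numbers $q_j'$. Part (1) for $\det\eb$ and its dual, read at $\rho\asymp1$ and at $\rho=|z|^\delta$, shows that $q'_j=q_j$.
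\end{proof}

\section{Proof of Theorem \ref{thm-main}}

Normalize $K$ so that the limit in Theorem \ref{thm-growth}(3) is $1$. For a metric $H'$ put $H'^{\,T}=\delta_{-T}^*H'$. This is the pull-back of $H'$ under $z\mapsto e^{-T}z$, in the frame $e^{\alpha_aT}e_a$. The rescaled base metrics converge smoothly to $\omega_0$.

The basis $\bar e_a$ identifies the graded spaces $G$ and $S=\bigoplus S_b$, though not their norms. A \emph{gauge} is an automorphism $g$ of this graded space that is regular off $\cc$, preserves the flag $G_b$, and acts on each $S_b$ by a constant $c_b>0$, with $\prod c_b^{r_b}=1$. Gauges commute with the $\delta^*_\tau$.

We will define what it means for a scale $T$ to be good. We then show that a long run of good scales never ends, and that such a run exists after a bounded change of $H$.

\subsection{Markings}

Let $b(a)$ be the block that contains $\bar e_a$. For each $j$ choose homogeneous bases of the $S_b$ that split $\bar w_j$. Number their members so that the $a$-th lies in $S_{b(a)}$, and let $w_{j,a}$ be its weight. Fix a large integer $k$, with $\alpha_a+k\geq\sum_jw_{j,a}d_j$ for all $a$.

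Let $W_a$ be the finite dimensional space of $\sigma\in G_{b(a)}$ that are homogeneous of degree $\alpha_a+k$, regular off $\cc$, and satisfy $\bar w_j(\sigma)\geq w_{j,a}$ for all $j$. Let $\overline W_a$ be defined in the same way from $S_1\oplus\dots\oplus S_{b(a)}$. For $\sigma_a$ in either space, write $\bar\sigma_a$ for its image in $S_{b(a)}$, and put
\[
\varphi(\sigma_a,H')=\log|\sigma_a|_{H'}-\sum_jw_{j,a}\log|f_j| .
\]
By \eqref{eq-sub}, $\varphi(\cdot,K)$ is bounded above on $B_1$ for elements of $\overline W_a$. A \emph{frame} is a tuple $\sigma=(\sigma_a)$ in $\prod W_a$ or in $\prod\overline W_a$. We have
\begin{equation}\label{eq-J}
\sigma_1\wedge\dots\wedge\sigma_r=J(\bar\sigma)\prod_jf_j^{\sum_aw_{j,a}-q_j}\;\bar e_1\wedge\dots\wedge\bar e_r ,
\end{equation}
where the exponents are integers and $J(\bar\sigma)$ is a homogeneous polynomial of fixed degree.

\begin{lemma}\label{lem-count}
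If $k$ is large, there is a compact set $\mathcal N$ of pairs $(s,s')$ of frames in $\prod\overline W_a$, with $J(\bar s)$ and $J(\bar s')$ coprime, such that the following holds. For any subspaces $U_a\subset\overline W_a$ with $\dim U_a=\dim W_a$, some pair in $\mathcal N$ consists of frames in $\prod U_a$.
\end{lemma}

\begin{proof}
We have $W_a=H^0(\PP,\mathcal G(k))$ and $\overline W_a=H^0(\PP,\mathcal S(k))$ for reflexive sheaves $\mathcal G,\mathcal S$ independent of $k$. The graded sheaf of $\mathcal G$ for the flag embeds in $\mathcal S$, with cokernel supported in codimension at least two. So $U_a$ has codimension $O(k^{n-3})$, and codimension zero if $n=2$.

We claim that $U_a$ generates $\mathcal S(k)$ at the generic point of every hypersurface $Q$. Fix $k_0$ with $\mathcal S(k_0)$ globally generated. If the claim fails, some section $s_0$ of $\mathcal S(k_0)$ is not in the $\CC(Q)$-span of $U_a$ in the generic fibre along $Q$. Multiply $s_0$ by the polynomials of degree $k-k_0$ in the $n-1$ coordinates of a finite linear projection $Q\to\PP^{n-2}$. This gives a subspace of dimension $\binom{k-k_0+n-2}{n-2}$ that meets $U_a$ trivially. For large $k$, independent of $Q$, this is impossible.

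Along each $Q$, the spaces $S_b$ have splitting bases whose members lie in the stalks of these sheaves. For such a basis, $J$ is a unit at $Q$. By the claim and multilinearity, some frame in $\prod U_a$ has $J$ not vanishing on $Q$. Hence a general pair of frames in $\prod U_a$ has coprime determinants. Coprimality is an open condition and Grassmannians are compact, so the pairs can be taken in a compact set.
\end{proof}

Fix a compact neighbourhood $\mathcal M$ of the set $\{(\bar s,\bar s'):(s,s')\in\mathcal N\}$ in which the determinants remain coprime. A \emph{marking} is a pair of frames $\sigma,\sigma'$ in $\prod W_a$, with constants $c_b>0$ such that $\prod c_b^{r_b}=1$ and
\[
\big(c_{b(a)}^{-1}\bar\sigma_a,\;c_{b(a)}^{-1}\bar\sigma'_a\big)_a\in\mathcal M .
\]
Markings exist: apply Lemma \ref{lem-count} to the graded spaces of the $W_a$.

\subsection{Compactness}

Fix $\delta$ so that Theorem \ref{thm-growth} applies to bases of all the $W_a$. Choose $N_0$ so that $\{\rho<T^{-N_0}\}$ has measure $o(1/T)$ in the unit sphere. Put
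\[
\Omega^T=\{e^{-T}\leq|z|\leq1,\ \rho\geq e^{-\delta T}\},\qquad A_T=\{1/2\leq|z|\leq1,\ \rho\geq T^{-N_0}\}.
\]
The map $z\mapsto e^{-T}z$ sends $\Omega^T$ into $\Omega_\delta$.

A sequence $(H_i,T_i)$ with $T_i\to\infty$ is \emph{admissible} if $H_i$ is a Hermitian-Einstein metric on $\{t>T_i\}\setminus D$, continuous up to the boundary sphere, with $\det H_i=\det H$ and $\sup\dist(H_i,H)=o(T_i)$. A sequence $\sigma_i\in W_a$ is \emph{$m$-bounded} if the integrals of $\varphi(\sigma_i,H_i^{T_i})^+$ over $A_{T_i}$ are at most $m$, or if the same holds over the part of $A_{T_i}$ in the unit sphere.

The functions $\varphi$ are subharmonic on $\Omega^T$, but they need not be so near $\cc$. The next lemma says that this defect disappears in the limit.

\begin{lemma}\label{lem-leak}
Let $(H_i,T_i)$ be admissible and let $\sigma_i\in W_a$ be $m$-bounded. For every $\kappa>0$ there is a function $\Phi\geq0$, continuous off $\cc$ and with $\int_{B_1}\Phi\leq\kappa$, such that for each $R<1$ and all large $i$,
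\[
\varphi(\sigma_i,H_i^{T_i})\leq\Phi+C(m,R)\quad\text{on }B_R\cap\Omega^{T_i}.
\]
\end{lemma}

\begin{proof}
Write $T=T_i$, and $\varphi$ for the left side. By Theorem \ref{thm-growth}(2), $\dist(H_i^T,I)=o(T)$ on compact sets off $\cc$. On such a set the mean of $\log|\sigma|_I$ is bounded below, uniformly for unit vectors $\sigma\in W_a$. So $m$-boundedness gives $\|\sigma_i\|\leq e^{o(T)}$ for a fixed norm on $W_a$.

It follows that $\varphi\leq M_0T$ on $\Omega^T$ for some $M_0$. In particular, the part of the annulus or sphere that lies in $\Omega^T\setminus A_T$ contributes only $o(1)$ to the integral of $\varphi^+$. Let $\theta>0$. By Theorem \ref{thm-growth}(1) and the choice of $k$, there is a nowhere dense algebraic $\Sigma\subset\cc$ such that, outside any given neighbourhood of $\Sigma$, we have $\varphi\leq\theta\delta T/2$ on $\Omega^T\cap\{\rho=e^{-\delta T}\}$ for large $i$.

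Take $\psi$ from Lemma \ref{lem-barrier} for $\Sigma$ and $M=2M_0/\delta$, and put
\[
\Phi=-\theta\log|f|+\psi+\theta|z|^{-1}.
\]
Its integral is as small as we wish. The rescaled Laplacian differs from $\Delta_0$ by $O(e^{-T}|z|)\nabla^2$. Since $\delta$ is small, the term $\theta|z|^{-1}$ absorbs this error, and $\Phi$ is superharmonic on $\Omega^T$ for large $i$. Moreover $\Phi>\varphi$ on the boundary pieces $\{\rho=e^{-\delta T}\}$ and $\{|z|=e^{-T}\}$. So $(\varphi-\Phi)^+$, extended by zero, is subharmonic on $B_1$. Now apply (F4).
\end{proof}

Below, convergence of homogeneous sections means convergence in a fixed finite dimensional space of rational sections.

\begin{lemma}\label{lem-compact}
Let $(H_i,T_i)$ be admissible, with markings $(\sigma_i,\sigma_i')$ all of whose members are $m$-bounded. After passing to a subsequence, there are gauges $g_i$, with the same constants $c_b$ as the markings, such that $g_i^{-1}\sigma_i\to s$ and $g_i^{-1}\sigma_i'\to s'$.

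For any such gauges, a subsequence of $g_i^*H_i^{T_i}$ converges smoothly on $B_1\setminus\cc$. The limit $H_\infty$ is Hermitian-Einstein for $\omega_0$, and has these properties.
\begin{enumerate}
\item $\det H_\infty=\det K$, and $\varphi(s_a,H_\infty),\varphi(s'_a,H_\infty)\leq C(m,R)$ on $B_R$.
\item Near general points of $\cc_j$, $H_\infty$ is mutually bounded with $\diag(|f_j|^{2w_{j,a}})$ in one of the frames $s,s'$.
\item In the frame $s$ we have $\dist(H_\infty,I)\leq C(m)+N|\log|fJ(\bar s)||$ on $B_{3/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the points of $\mathcal M$ given by the markings converge. Then the determinants $J_i,J_i'$ of the two frames converge to coprime polynomials $J,J'$. By Lemma \ref{lem-leak}, the sections have bounded length on compact subsets of $B_1\setminus\cc$. By \eqref{eq-J} and Theorem \ref{thm-growth}(3), the length of $\sigma_{1,i}\wedge\dots\wedge\sigma_{r,i}$ is comparable there to $|J_i|$. So by Cramer's rule, the transition matrix between the two frames is bounded on compact sets off $\cc\cup\{J=0\}$.

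Dropping the index $i$, write the matrices of the frames as $cu\tilde\sigma$ and $cu'\tilde\sigma'$. Here $c=\diag(c_b)$, the pair $(\tilde\sigma,\tilde\sigma')\in\mathcal M$ is block diagonal, and $u,u'$ are block unipotent. The entries of $u$ and $u'$ have the form $p/(fJ_i)^N$ and $p'/(fJ_i')^N$, with polynomials $p,p'$ of fixed degrees. Call a rational function of this kind bounded if its numerator is bounded in $i$. We have shown that $u^{-1}u'$ is bounded.

We make $u$ and $u'$ bounded by multiplying both on the left by a unipotent gauge, working outwards from the diagonal. Suppose the blocks closer to the diagonal are already bounded. For an entry in the next block, boundedness of $u^{-1}u'$ says that $p'J_i^N-pJ_i'^N$ is bounded. The kernel of the linear map $(p,p')\mapsto p'J_i^N-pJ_i'^N$ consists of the pairs $(p_0J_i^N,p_0J_i'^N)$. This also holds in the limit, by coprimality, so the rank does not drop. Hence $(p,p')$ differs from such a pair by a bounded one. Subtracting $p_0/f^N$ from both entries is achieved by a unipotent gauge, which changes neither the earlier blocks nor $u^{-1}u'$. After finitely many steps, increasing $N$ as needed, we obtain the gauges $g_i$.

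On compact subsets of $B_1\setminus\cc$, the bounds on the sections and on their wedge product give
\[
\dist(g_i^*H_i^{T_i},I)\leq C+N|\log|J_i|| .
\]
The left side is subharmonic, so it is locally bounded. Now (F2) gives smooth convergence. Letting $\kappa\to0$ in Lemma \ref{lem-leak} proves (1).

By \eqref{eq-J}, the length of $s_1\wedge\dots\wedge s_r$ is a constant multiple of $|J|\prod_{j,a}|f_j|^{w_{j,a}}$. Together with (1), this gives (3). It also gives (2) if $f_j$ does not divide $J$. Otherwise use $s'$.
\end{proof}

\subsection{Good scales}

Let $\mathcal Z\subset\RR$ be the set of numbers
\[
\sum_jd_j\sum_{a\in I_j}w_{j,a}-\sum_{a\in I_0}\alpha_a+l,\qquad I_0,I_j\subset\{1,\dots,r\},\quad l\in\ZZ .
\]
It is a finite union of cosets of $\ZZ$. Fix $\gamma\in(0,1)$ such that $[-r\gamma,r\gamma]$ contains no nonzero element of $\mathcal Z$. Fix a ball $B_*$ with closure in $B_{1/2}\setminus\cc$. Let $m_*$ be larger than the integrals of $\varphi(\cdot,K)^+$ over $B_1$, for all members of all pairs in $\mathcal N$.

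\begin{definition}
The scale $T$ is \emph{good} for a metric $H'$ if there is a marking all of whose members satisfy $\int_{A_T}\varphi(\cdot,H'^{\,T})^+\leq m_*$, and if $|\Psi(H'^{\,T})|\leq\gamma$ on $B_*$.
\end{definition}

\begin{lemma}\label{lem-restore}
In the situation of Lemma \ref{lem-compact}, suppose that $H_\infty$ is homogeneous. Then the gauges can be modified so that $H_\infty=K$. Along a subsequence, for each fixed integer $l\geq1$, the scale $T_i+l$ is good for $H_i$ when $i$ is large.
\end{lemma}

\begin{proof}
Let $\sigma$ be the wedge product of the $\bar e_a$ that span $G_b$. The function $\log|\sigma|_{H_\infty}-\log|\sigma|_K$ is subharmonic off $\cc$, because its second term is harmonic. The frames $s,s'$ respect the flag, and their images in the $S_b$ split $\bar w_j$ when $f_j$ does not divide their determinant. So by Lemma \ref{lem-compact}(2) this function is bounded near general points of $\cc$. By Lemma \ref{lem-remove} it extends subharmonically to $\CC^n$. Being scale invariant, it is constant. Its Laplacian is a multiple of the squared norm of the second fundamental form of $G_b$. Hence every $G_b$ is parallel for $H_\infty$.

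The induced metric on $S_b$ is thus homogeneous, adapted and Hermitian-Einstein. By Proposition \ref{prop-cone} it is a multiple of $K_b$. The orthogonal splitting of the flag is holomorphic, homogeneous and of moderate growth, so it is rational. Therefore $g^*H_\infty=K$ for a gauge $g$, and we replace $g_i$ by $g_ig$.

Expand an element $\sigma\in W_a$ in the frame $\sigma_i$. By Cramer's rule, the coefficient of $\sigma_{a',i}$ has the form
\[
\frac{p}{J_i}\prod_jf_j^{\lceil w_{j,a}-w_{j,a'}\rceil},
\]
with $p$ a polynomial of fixed degree. So the spaces $g_i^{-1}W_a$ lie in a fixed finite dimensional space of sections regular off $\cc$. Along a subsequence they converge to a space $U_a$ of the same dimension.

Suppose $\tilde\sigma_i\in W_a$ and $g_i^{-1}\tilde\sigma_i\to\tilde s\in U_a$. Then the polynomials $p$ are bounded, and on $\Omega^{T_i}$
\[
\varphi(\tilde\sigma_i,H_i^{T_i})\leq C+|\log|J_i||+\max_{a'}\varphi(\sigma_{a',i},H_i^{T_i}).
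\]
So $\tilde\sigma_i$ is $m'$-bounded for some $m'$. By Lemma \ref{lem-leak}, $\varphi(\tilde s,K)$ is bounded above on $B_{1/2}$. Since $K$ is adapted to $S$, this means that $\tilde s\in\overline W_a$. Hence $U_a\subset\overline W_a$.

By Lemma \ref{lem-count}, $\prod U_a$ contains a pair of frames from $\mathcal N$. Its approximations in $\prod W_a$ are markings for large $i$, with the constants of the gauges $g_i$. For $\sigma\in W_a$ we have
\begin{equation}\label{eq-shift}
\varphi(\sigma,H_i^{T+l})(z)=\varphi(\sigma,H_i^T)(e^{-l}z)+l\Big(\alpha_a+k-\sum_jw_{j,a}d_j\Big).
\end{equation}
The same identity holds for $K=K^T$. By Lemma \ref{lem-leak} and dominated convergence, the integrals over $A_{T_i+l}$ for these markings converge to the corresponding integrals for $K$, which are less than $m_*$. Finally $|\Psi|$ is gauge invariant, and $\Psi(K)=0$.
\end{proof}

The next proposition takes the place of the monotonicity formula.

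\begin{proposition}\label{prop-liouville}
Suppose that for every fixed integer $l\geq0$, the sequence $(H_i,T_i-l)$ is admissible and $T_i-l$ is good for $H_i$ when $i$ is large. Then, along a subsequence, $g_i^*H_i^{T_i}\to K$ on $B_1\setminus\cc$ for some gauges $g_i$, and $T_i+1$ is good for $H_i$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-restore}, it suffices to show that the limit $H_\infty$ at the scales $T_i$ is homogeneous.

\emph{Step 1: comparison with dilations.} Pass to a subsequence along which Lemma \ref{lem-compact} applies at the scales $T_i-l$ for every $l$. For $|\tau|\leq1/10$, the gauge invariant functions
\[
u_{\tau,i}=\Tr\big(H_i^{T_i},\delta_\tau^*H_i^{T_i}\big)
\]
then converge on $\CC^n\setminus\cc$ to a function $u_\tau$.

Let $H'$ be the limit at the scales $T_i-l$. By Lemma \ref{lem-compact}(2), $H'$ and $\delta_\tau^*H'$ are comparable to the same diagonal model near general points of $\cc$, because the frames are homogeneous. So $\dist(H',\delta_\tau^*H')$ extends subharmonically. By Lemma \ref{lem-compact}(3) and (F4), it is bounded on $B_{1/2}$ by a constant independent of $l$. Here we use that $J(\bar s)$ stays in a compact set of nonzero polynomials.

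Thus $u_\tau$ is bounded and subharmonic on $\CC^n$. By (F4), $u_\tau(e^lz)\to\sup u_\tau$ in measure as $l\to\infty$. Choose $l_i\to\infty$ so slowly that the scales $T_i-l_i$ are admissible and good, and that $u_{\tau,i}(e^{l_i}z)\to\sup u_\tau$ in measure on $B_{1/2}$ for a countable dense set of $\tau$. Let $H_-$ be a limit at these scales. By continuity in $\tau$, $\Tr(H_-,\delta_\tau^*H_-)$ is constant for every small $\tau$. On the dense set this constant is $\sup u_\tau$.

By (F1), $H_-^{-1}\delta_\tau^*H_-$ is parallel. Differentiating at $\tau=0$, we see that $\Psi=\Psi(H_-)$ is parallel on $B_{1/2}\setminus\cc$. Goodness gives $|\Psi|\leq\gamma$.

\emph{Step 2: $\Psi=0$.} By \eqref{eq-LB}, $L\Psi=0$. So $\Psi$ is holomorphic, homogeneous of degree zero and of moderate growth, hence rational. Let $\zeta$ be an eigenvalue. Its generalized eigenbundle is a parallel graded subspace, of rank $r'$ say. Let $\sigma$ be a homogeneous generator of its determinant. Since $\nabla_\xi=L+\Psi$,
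\[
\xi\log|\sigma|_{H_-}^2=d(\sigma)+r'\zeta .
\]
For a hypersurface $Q=\{f_Q=0\}$, let $o_Q$ be the exponent with $|\sigma|_{H_-}\asymp|f_Q|^{o_Q}$ at its general points. It is an integer if $Q\not\subset\cc$. If $Q=\cc_j$, it is an integer plus a sum of $r'$ of the weights $w_{j,a}$, by Lemma \ref{lem-compact}(2). By \eqref{eq-sub} in rank one, $\log|\sigma|_{H_-}-\sum o_Q\log|f_Q|$ is harmonic near $0$. Applying $\xi$ and evaluating at $0$, we get
\[
r'\zeta=\sum_Qo_Q\deg Q-d(\sigma)\in\mathcal Z .
\]
Since $|\zeta|\leq\gamma$, this forces $\zeta=0$. So $\Psi$ is nilpotent.

On the algebra of parallel endomorphisms, $L=-\ad\Psi$ by \eqref{eq-LB}. So $\exp(2\pi\ii L)$ is unipotent there. It is also conjugation by $\diag(e^{2\pi\ii\alpha_a})$, which is semisimple. Hence $\ad\Psi=0$ on this algebra, which contains $\Psi^*$. A normal nilpotent endomorphism vanishes, so $\Psi=0$.

Therefore $H_-$ is homogeneous, and $\sup u_\tau=2r$ for a dense set of small $\tau$. As $\Tr\geq2r$, with equality only for equal metrics, $H_\infty$ is homogeneous.
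\end{proof}

We do not know a priori that $H$ has any good scale. We produce good scales by changing the boundary values.

\begin{lemma}\label{lem-start}
There is an admissible sequence $(H_i,T_i')$ such that, for each fixed integer $l\geq1$, the scale $T'_i+l$ is good for $H_i$ when $i$ is large.
\end{lemma}

\begin{proof}
Take any $T_i\to\infty$, and fix a marking $(\sigma,\sigma')$ with all constants $1$. Let $g_i=\diag(c_b)$, where $c_b=\exp(-\sqrt{T_i}\,(b-b_0))$ and $b_0$ makes $\det g_i=1$. The frames $\sigma_{a,i}=c_{b(a)}\sigma_a$ and $\sigma'_{a,i}=c_{b(a)}\sigma'_a$ form markings. We have
\begin{equation}\label{eq-start}
g_i^{-1}\sigma_{a,i}=\bar\sigma_a+O(e^{-\sqrt{T_i}}),
\end{equation}
and likewise for $\sigma'$.

Work in the coordinates of scale $T_i$. Let $K_i$ be the metric with $g_i^*K_i=K$, multiplied by the scalar function that makes $\det K_i=\det H^{T_i}$. This function tends to $1$ on $\Omega^{T_i}$. Let $X_i$ be the part of $A_{T_i}$ in the unit sphere. By Theorem \ref{thm-growth}(2), $\dist(K_i,H^{T_i})=o(T_i)$ near $X_i$. Interpolating along geodesics, we get a smooth metric $\hat H_i$ that equals $K_i$ on $X_i$ and equals $H^{T_i}$ outside a small compact neighbourhood of $X_i$. It has the same determinant as $H^{T_i}$, and lies at distance $o(T_i)$ from it.

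Solve the Dirichlet problem with data $\hat H_i$ on an exhaustion of the complement of the divisor in $B_1$. The mean curvature of $\hat H_i$ is bounded, so by \eqref{eq-lmax} the solutions lie within $C_i(1-|z|^2)$ of $\hat H_i$. A limit of them defines a Hermitian-Einstein metric $H_i$, with $H_i^{T_i}=\hat H_i$ on the sphere. The bounded functions $\dist(H_i,H)$ and $\log(\det H_i/\det H)$ extend across $D$ as a subharmonic and a harmonic function. By the maximum principle, $(H_i,T_i)$ is admissible.

On $X_i$ we have $\rho\geq T_i^{-N_0}$. So by \eqref{eq-start} the functions $\varphi$ of our markings are bounded above on $X_i$. Lemma \ref{lem-compact} now gives a limit $H_\infty$ of $g_i^*H_i^{T_i}$, with $s=\bar\sigma$ and $s'=\bar\sigma'$. Thus $H_\infty$ is adapted to $S$, just as $K$ is. So $\Tr(H_\infty,K)$ is bounded and subharmonic near $0$.

By (F2) and (F4), along a sequence $l\to\infty$ the metrics $\delta_{-l}^*H_\infty$ converge to a metric $H'$ with $\Tr(H',K)$ constant. Then $K^{-1}H'$ is parallel, so $H'$ is homogeneous by \eqref{eq-LB}. Also the functions $\varphi(\bar\sigma_a,\delta_{-l}^*H_\infty)$ and $\varphi(\bar\sigma'_a,\delta_{-l}^*H_\infty)$ are bounded above on $B_1$, uniformly in $l\geq1$.

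Put $T_i'=T_i+l_i$, where $l_i\to\infty$ slowly along this sequence. By \eqref{eq-shift}, Lemma \ref{lem-leak} and dominated convergence, the same markings are $m$-bounded at the scales $T_i'$ for some $m$, and $g_i^*H_i^{T_i'}\to H'$. Apply Lemma \ref{lem-restore}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take $(H_i,T_i')$ from Lemma \ref{lem-start}. There is an integer $l_0$ with the following property for all $i\geq l_0$ and $T\geq T_i'+l_0$: if $T-l_0,\dots,T$ are good for $H_i$, then so is $T+1$. Otherwise a sequence of counterexamples with $l_0\to\infty$ would contradict Proposition \ref{prop-liouville}.

For large $i$, the scales $T_i'+1,\dots,T'_i+l_0+1$ are good. Fix such an $i$ and put $\widetilde H=H_i$. By induction, all scales $T_i'+l$ with $l\geq1$ are good for $\widetilde H$.

Let $T_p\to\infty$ be any sequence of these scales. Apply Proposition \ref{prop-liouville} to $(\widetilde H,T_p)$. Along a subsequence, $g_p^*\widetilde H^{T_p}\to K$ on $B_1\setminus\cc$ for some gauges $g_p$.

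The function $\Tr(H,\widetilde H)$ is bounded and subharmonic near $0$. By (F2) and (F4), a subsequence of $g_p^*H^{T_p}$ converges smoothly to a metric $H'$ with $\Tr(H',K)$ constant. So $h=K^{-1}H'$ is parallel, and hence holomorphic and homogeneous. In the frames given by $g_ph^{-1/2}$, the limit is $K$.

Since $K$ is homogeneous, the same conclusion holds after a bounded complex shift of the scales. It therefore holds along a subsequence of any sequence $\lambda\to0$, and on balls of any radius. The limit is always $K$, which proves the theorem.
\end{proof}

\section{Appendix}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

\begin{lemma}\label{lem-remove}
Let $u$ be upper semicontinuous off $\{F=0\}$, with $\Delta u\geq-C$ and $u\leq C(1+|\log|F||)$. If $u$ is bounded above near general points of $\{F=0\}$, then $u$ extends across this set with $\Delta u\geq-C$.
\end{lemma}

\begin{proof}
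Assume $|F|<1$. A hypersurface is polar, so it is removable for functions that are bounded above. This proves the assertion outside an analytic set $\Sigma$ of codimension at least two. Applied to $u+C\log|F|$, it shows that $\Delta u+C+C\Delta\log|F|$ is a positive measure everywhere. The measure $\Delta\log|F|$ does not charge $\Sigma$.
\end{proof}

\begin{lemma}\label{lem-curv}
If $\Lambda_0F_K=0$ and $\dist(K,I)\leq M$ on a ball of radius $R$, then $|F_K|_K\leq Ce^{CM}R^{-2}$ at the centre.
\end{lemma}

\begin{proof}
Take $R=1$. The distance between $K$ and a translate of $K$ is subharmonic. So the operator norm of $K^{-1}\partial_vK$ is subharmonic for each constant real vector $v$. The inequality $\Delta_0\tr K\geq C^{-1}e^{-CM}|K^{-1}\partial K|^2$ bounds this norm in $L^2$, hence pointwise, by $Ce^{CM}$. Thus $\dist(K,K(0))\leq1$ on a ball of radius $C^{-1}e^{-CM}$. Apply (F2) on this ball, in a frame that is orthonormal for $K(0)$.
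\end{proof}

\begin{lemma}\label{lem-barrier}
Let $\Sigma$ be a nowhere dense algebraic subset of $\cc\subset\PP$, and let $M,\kappa>0$. There are a neighbourhood $U_\Sigma$ of $\Sigma$ and a $\Delta_0$-harmonic function $\psi=\mu t+\psi_0$ on $\CC^n\setminus\cc$ such that:
\begin{enumerate}
\item $\mu\geq0$, $\psi_0\geq0$ is scale invariant, and $\mu+\|\psi_0\|_{L^1(\PP)}\leq\kappa$;
\item $\psi_0\geq M|\log\rho|-C$ over $U_\Sigma$;
\item $|\nabla^2\psi|\leq C|z|^{-2}\rho^{-2n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $n=2$, then $\Sigma$ is empty and we take $\psi=0$. Otherwise let $\mathcal G\geq C^{-1}\dist^{4-2n}$ be a Green function of $\PP$. Let $U'$ be the $\eps$-neighbourhood of $\Sigma$, and put
\[
\psi_0=M'\int_{\cc\cap U'}\mathcal G(\cdot,p)\,d\mathrm{vol}_\cc(p).
\]
Off $\cc$, the Laplacian of $\psi_0$ on $\PP$ is a constant proportional to $M'\mathrm{vol}(\cc\cap U')$. So $\psi_0+\mu t$ is harmonic for a proportional $\mu$, and (1) holds when $\eps$ is small in terms of $M'$.

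Let $U_\Sigma$ be the $\eps/2$-neighbourhood of $\Sigma$. By Lelong's inequality, $\cc$ has volume at least $C^{-1}R^{2n-4}$ in each small ball of radius $R$ centred on it. So at a point of $U_\Sigma$ at distance $d<\eps/8$ from $\cc$, we have $\psi_0\geq C^{-1}M'\log(\eps/4d)$, with $C$ independent of $\eps$. Since $C^{-1}d^{\deg f}\leq\rho\leq Cd$, we get (2) for a large $M'$ independent of $\eps$. Differentiating the kernel gives (3).
\end{proof}

The next lemma is standard for parabolic sheaves on surfaces; compare \cite{Mo}.

\begin{lemma}\label{lem-basis}
Let $R$ be a regular local ring of dimension two with parameters $x,y$ and fraction field $\KK$. Let $w_x,w_y$ be norms on $\KK^r$ for $\ord_x,\ord_y$. Then some basis of $R[1/xy]^r$ splits both norms.
\end{lemma}

\begin{proof}
The module $M=\{v\in R[1/xy]^r:w_x(v)\geq0,\ w_y(v)\geq0\}$ is reflexive, hence free. The norms define flags of subbundles in $M/xM$ and in $M/yM$. Choose a basis of $M/(x,y)M$ that splits both induced flags. Extend each basis vector along each of the two axes, within the appropriate step of the flag. The two extensions glue to an element of $M/xyM$, which we lift to $M$.
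\end{proof}

Finally we prove the existence statement used in Proposition \ref{prop-cone}. We reduce it to the theorem of Simpson \cite{Si}, in the form given by Zhang, Zhang and Zhang \cite[Theorem 1.1]{ZZZ}. On the complement of a divisor in a compact Gauduchon manifold, it says the following. If $k$ has bounded mean curvature and is analytically stable, then there is a metric, mutually bounded with $k$, whose mean curvature is a constant multiple of the identity. Analytic stability is the slope inequality for saturated subsheaves on the complement, with the degree
\[
\int\big(\tr(\pi\,\ii\Lambda_\omega F_k)-|\db\pi|^2\big),
\]
where $\pi$ is the orthogonal projection onto the subsheaf.

\begin{proposition}\label{prop-exist}
Let $X$ be a projective manifold with a Gauduchon metric $\omega$, and let $Z$ be any divisor. Let $w_Q$ be norms on $\CC(X)^r$, indexed by the prime divisors, and split by the standard basis with weights zero for $Q\not\subset Z$. Give a subspace the degree $\sum w_Q(\sigma)\deg_\omega Q$, where $\sigma$ generates its determinant. If this parabolic structure is stable, then it has an adapted metric on $X\setminus Z$ whose mean curvature is a constant multiple of the identity.
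\end{proposition}

\begin{proof}
Let $\rho_Q$ be the length of the canonical section of $\oo(Q)$ for a smooth metric. For a nonzero vector or multivector $\sigma$, put $\mathbf m(\sigma)=\prod_Q\rho_Q^{w_Q(\sigma)}$.

\emph{Step 1: a reference metric.} Choose finitely many vectors $\sigma_p$, including the standard basis and a splitting basis for each component of $Z$. Define $k_0$ by its dual norm
\[
|\phi|^2=\sum_p|\phi(\sigma_p)|^2/\mathbf m(\sigma_p)^2 .
\]
This metric is adapted. Off $Z$ it is a quotient of a sum of line bundles of bounded curvature, so $\ii\Lambda_\omega F_{k_0}\geq-C$.

Let $e$ be the standard generator of the determinant, and $\chi_0=\log(\mathbf m(e)^2/|e|_{k_0}^2)$. By the Cauchy-Binet formula $\chi_0$ is bounded above, and we subtract a constant so that $\chi_0\leq0$. It is bounded near general points of $Z$, and has at most logarithmic growth. Taking the trace of the curvature gives $|\Lambda_\omega F_{k_0}|\leq\Delta\chi_0+C$.

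Solve $\ii\Lambda_\omega F_{k_1}+\log(k_0^{-1}k_1)=0$ on an exhaustion of $X\setminus Z$, by (F3). By \eqref{eq-lmax},
\[
(\Delta-1)\big(\dist(k_1,k_0)+\chi_0\big)\geq-C .
\]
So $\dist(k_1,k_0)\leq C-\chi_0$, and we may pass to a limit. The resulting metric $k_1$ is adapted, and its mean curvature is at most $C-\chi_0$, which lies in every $L^p$.

Repeat this with $k_1$ in place of $k_0$. The new metric $k$ satisfies $\dist(k,k_1)\leq v$, where $v$ is the bounded solution of $(1-\Delta)v=C-\chi_0$ on $X$. So $k$ is adapted and has bounded mean curvature.

\emph{Step 2: subsheaves of finite degree are algebraic.} Let $\mathcal S$ be a saturated subsheaf on $X\setminus Z$ with $\db\pi\in L^2$. Work in a polydisc around a general point of $Z=\{y=0\}$. The metric $k$ and the diagonal model induce two singular metrics on $\det\mathcal S$, with bounded ratio. For the second one, minus the curvature is the closed positive current
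\[
\ii\partial\db\log\sum_I|s_I|^2|y|^{2a_I},
\]
where $s_I$ are the Pl\"ucker coordinates of a local generator and $a_I$ are sums of weights. For the first one, the trace of the curvature is integrable. Test the difference against cut-off functions of $Z$ whose second derivatives are bounded in $L^1$. This shows that the current has finite mass near $Z$.

By the Skoda-El Mir theorem \cite[III.2.3]{De}, the current extends across $Z$, with a plurisubharmonic potential $u$. Multiplying the second metric by $e^{-u}$ makes $\det\mathcal S$ a flat unitary line bundle on the punctured polydisc. So it has a generator with $\sum|s_I|^2|y|^{2a_I}=e^u|y|^{2c}$ for some real $c$. The $s_I$ are then meromorphic along $Z$. By Levi's extension theorem and Chow's theorem, $\mathcal S$ comes from a subspace of $\CC(X)^r$.

\emph{Step 3: the degrees agree.} Let $\sigma$ generate the determinant of such a subspace, and put $\chi=\log|\sigma|_k-\log\mathbf m(\sigma)$. By Lemma \ref{lem-remove}, $\Delta\chi\geq-C$ on $X$. The measure $\Delta\chi$ does not charge $Z$. Indeed, $\chi$ is locally bounded outside an analytic set of codimension two. Moreover $\chi$ is bounded below by a multiple of the logarithm of the length of a holomorphic section, up to a constant. So balls of radius $R$ have mass $O(R^{2\dim X-2}|\log R|)$, and sets of codimension two have mass zero.

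Since $\omega$ is Gauduchon, $\Delta\chi$ has total mass zero. This says that the analytic degree is a fixed positive multiple of the parabolic degree. Hence $k$ is analytically stable, and the quoted theorem applies.
\end{proof}

\begin{remark}\label{rem-local}
For a parabolic germ, define $k_0$ and $\chi_0$ in the same way with $\mathbf m(\sigma)=\prod|f_P|^{w_P(\sigma)}$. Then $|\Lambda_\omega F_{k_0}|\leq\Delta\chi_0$. The solutions of the Hermitian-Einstein Dirichlet problem with data $k_0$, on an exhaustion of a ball minus $D$, lie within $-\chi_0$ of $k_0$. So every parabolic germ has an adapted Hermitian-Einstein metric. Theorem \ref{thm-main} applies to these metrics, and to those of Proposition \ref{prop-exist} at every point of $X$ when $\dim X\geq2$.
\end{remark}

\begin{thebibliography}{JSW18}

\bibitem[BS94]{BS} S. Bando and Y.-T. Siu, \emph{Stable sheaves and Einstein-Hermitian metrics}, in Geometry and analysis on complex manifolds, World Scientific, 1994, 39--50.

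\bibitem[Biq96]{Bi} O. Biquard, \emph{Sur les fibr\'es paraboliques sur une surface complexe}, J. London Math. Soc. 53 (1996), 302--316.

\bibitem[CS20a]{CS1} X. Chen and S. Sun, \emph{Singularities of Hermitian-Yang-Mills connections and Harder-Narasimhan-Seshadri filtrations}, Duke Math. J. 169 (2020); arXiv:1707.08314.

\bibitem[CS20b]{CS2} X. Chen and S. Sun, \emph{Algebraic tangent cones of reflexive sheaves}, Int. Math. Res. Not. (2020); arXiv:1808.02172.

\bibitem[CS21]{CS3} X. Chen and S. Sun, \emph{Reflexive sheaves, Hermitian-Yang-Mills connections, and tangent cones}, Invent. Math. 225 (2021); arXiv:1912.09561.

\bibitem[Dem]{De} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book.

\bibitem[Don92]{Do} S. K. Donaldson, \emph{Boundary value problems for Yang-Mills fields}, J. Geom. Phys. 8 (1992), 89--122.

\bibitem[DS17]{DS} S. Donaldson and S. Sun, \emph{Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry, II}, J. Differential Geom. 107 (2017), 327--371.

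\bibitem[GT01]{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[Gro61]{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie}, Publ. Math. IH\'ES 11 (1961).

\bibitem[Had26]{Ha} Y. Hada, \emph{Optimal algebraic tangent cone of torsion-free sheaves via valuations}, arXiv:2602.01112.

\bibitem[Har71]{Hs} R. Hartshorne, \emph{Ample vector bundles on curves}, Nagoya Math. J. 43 (1971), 73--89.

\bibitem[JSW18]{JSW} A. Jacob, H. S\'a Earp and T. Walpuski, \emph{Tangent cones of Hermitian Yang-Mills connections with isolated singularities}, Math. Res. Lett. 25 (2018); arXiv:1610.08283.

\bibitem[JL25]{JL} T. Jiang and J. Li, \emph{Kobayashi-Hitchin correspondence for saturated reflexive parabolic sheaves on K\"ahler manifolds}, arXiv:2506.03579.

\bibitem[Kar26]{Ka} A. Karmakar, \emph{Donaldson-Sun theory in the conic case}, arXiv:2608.18432.

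\bibitem[KM93]{KM} P. Kronheimer and T. Mrowka, \emph{Gauge theory for embedded surfaces, I}, Topology 32 (1993), 773--826.

\bibitem[Lan26]{Lr} A. Langer, \emph{Intersection theory and Chern classes on normal varieties II}, arXiv:2611.21118.

\bibitem[Lan75]{La} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975), 88--110.

\bibitem[Li00]{Li} J. Li, \emph{Hermitian-Einstein metrics and Chern number inequalities on parabolic stable bundles over K\"ahler manifolds}, Comm. Anal. Geom. 8 (2000), 445--475.

\bibitem[LN99]{LN} J. Li and M. S. Narasimhan, \emph{Hermitian-Einstein metrics on parabolic stable bundles}, Acta Math. Sin. 15 (1999), 93--114.

\bibitem[LT25]{LT} X. Li and G. Tian, \emph{Hermitian-Einstein metrics on parabolic bundles over compact complex surfaces}, arXiv:2506.15458.

\bibitem[LT26]{LT2} X. Li and G. Tian, \emph{Compactification of parabolic Hermitian-Einstein moduli spaces on complex surfaces}, arXiv:2610.38958.

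\bibitem[MS80]{MS} V. B. Mehta and C. S. Seshadri, \emph{Moduli of vector bundles on curves with parabolic structures}, Math. Ann. 248 (1980), 205--239.

\bibitem[Moc06]{Mo} T. Mochizuki, \emph{Kobayashi-Hitchin correspondence for tame harmonic bundles and an application}, Ast\'erisque 309 (2006).

\bibitem[SS92]{SS} L. M. Sibner and R. J. Sibner, \emph{Classification of singular Sobolev connections by their holonomy}, Comm. Math. Phys. 144 (1992), 337--350.

\bibitem[Sim88]{Si} C. Simpson, \emph{Constructing variations of Hodge structure using Yang-Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988), 867--918.

\bibitem[SW01]{SW} B. Steer and A. Wren, \emph{The Donaldson-Hitchin-Kobayashi correspondence for parabolic bundles over orbifold surfaces}, Canad. J. Math. 53 (2001), 1309--1339.

\bibitem[Tia00]{Ti} G. Tian, \emph{Gauge theory and calibrated geometry, I}, Ann. of Math. 151 (2000), 193--268.

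\bibitem[Zha05]{Zh} X. Zhang, \emph{Hermitian-Einstein metrics on holomorphic vector bundles over Hermitian manifolds}, J. Geom. Phys. 53 (2005), 315--335.

\bibitem[ZZZ21]{ZZZ} C. Zhang, P. Zhang and X. Zhang, \emph{Higgs bundles over non-compact Gauduchon manifolds}, Trans. Amer. Math. Soc. 374 (2021); arXiv:1804.08994.

\end{thebibliography}

\end{document}
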